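\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\um}{\underline{m}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Point defects for a general vacuum manifold]{Motion of point defects for the Ginzburg--Landau flow with a general vacuum manifold}
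\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the planar gradient flow of
\[
E_\eps(u)=\int_\Omega \frac12|\nabla u|^2+\frac{1}{\eps^2}F(u),
\]
where $F$ vanishes on an arbitrary closed manifold $\NN$. The main example is the Landau--de Gennes energy of nematic liquid crystals. We derive the law of motion of the point defects as $\eps\to0$, until they collide or reach the boundary, for data with bounded excess energy. Away from the defects the limit is a quasi-stationary singular harmonic map, and the force on each defect is a residue of its Hopf differential. If the harmonic maps form a continuum, the force is an average over a connected set of them. We show that no averaging occurs in bounded domains when $\NN$ has non-positive curvature, for well-prepared data on a stable branch, and for at most three defects in the plane. In the last case the law is explicit. In particular, two Landau--de Gennes defects at distance $D$ annihilate at time $D^2/8$.
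\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns the motion of point defects in media whose ground states form an arbitrary closed manifold. Let $\NN\subset\R^\ell$ be a smooth, closed, connected submanifold. Let $F\in C^\infty(\R^\ell)$ be a non-negative potential with $F^{-1}(0)=\NN$ such that, for some $R_0$ with $\NN\subset B_{R_0}$,
\begin{equation}\label{F}
\begin{aligned}
D^2F(y)[\xi,\xi]&>0 &&\text{for } y\in\NN,\ 0\neq\xi\perp T_y\NN,\\
\nabla F(y)\cdot y&\ge0 &&\text{for } |y|\ge R_0 .
\end{aligned}
\end{equation}
The domain $\Omega$ is either a smooth bounded domain of $\R^2$, with a smooth boundary datum $g\colon\partial\Omega\to\NN$, or the whole plane. We set
\[
L:=|\log\eps|,\qquad e_\eps(u):=\frac12|\nabla u|^2+\frac{F(u)}{\eps^2},\qquad E_\eps(u;U):=\int_U e_\eps(u),
\]
and $E_\eps(u):=E_\eps(u;\Omega)$. We study the gradient flow
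\begin{equation}\label{flow}
\begin{cases}
\dfrac1L\,\partial_tu_\eps=\Delta u_\eps-\dfrac1{\eps^2}\nabla F(u_\eps)&\text{in }\Omega\times(0,\infty),\\[2mm]
u_\eps=g\ \text{ on }\partial\Omega,\qquad u_\eps(0)=u_\eps^0 .
\end{cases}
\end{equation}
In the one-constant Landau--de Gennes model, $u$ is a symmetric traceless $3\times3$ matrix and
\[
F(u)=k_0-k_1\tr u^2-k_2\tr u^3+k_3(\tr u^2)^2,\qquad k_1,k_2,k_3>0,
\]
with $k_0$ chosen so that $\min F=0$. Then \eqref{F} holds and $\NN\simeq\R P^2$. Biaxial nematics and frame fields lead to manifolds with non-abelian fundamental group \cite{Mermin,MRVS1}.

When $\NN$ is a circle, the vortices of \eqref{flow} follow the gradient flow of the renormalized energy of Bethuel, Brezis and H\'elein \cite{BBH}. This was proved by Lin \cite{Lin} and by Jerrard and Soner \cite{JS}, and later by a variational method by Sandier and Serfaty \cite{SS}. The result has been extended past collisions \cite{BOS,Serfaty}, to surfaces \cite{ChenSternberg,CS1,CS2} and to easy-plane ferromagnets \cite{KMMS}. For other manifolds there is a static theory, developed in \cite{GM,Canevari} and, in full generality, by Monteil, Rodiac and Van Schaftingen \cite{MRVS1,MRVS2}. To our knowledge, no law of motion has been proved when $\NN$ is curved or $\pi_1(\NN)$ is non-abelian. This includes the Landau--de Gennes flow for $3\times3$ tensors.

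We recall the static notions that we need. A \emph{charge} $\sigma$ is a free homotopy class of loops in $\NN$, that is, a conjugacy class in $\pi_1(\NN)$. If $\lambda(\sigma)$ is the least length of a loop in $\sigma$, we set
\[
m(\sigma):=\frac{\lambda(\sigma)^2}{4\pi}.
\]
We say that $\sigma$ \emph{splits} into $\sigma^1,\dots,\sigma^k$ if $\sigma$ is contained in the product set $\sigma^1\cdots\sigma^k$. A non-trivial charge is \emph{strictly atomic} if $m(\sigma)<\sum_im(\sigma^i)$ for every splitting into $k\ge2$ non-trivial charges. The shortest non-trivial charges always have this property. For the circle, the strictly atomic charges are the degrees $\pm1$. For $\R P^2$, the only non-trivial charge is strictly atomic.

Throughout the paper we fix $n\geq1$ and strictly atomic charges $\sigma_1,\dots,\sigma_n$, and we write $m_j:=m(\sigma_j)$ and $M:=\sum_jm_j$. Let $\A$ be the set of $n$-tuples $a=(a_1,\dots,a_n)$ of distinct points of $\Omega$, and let
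\[
\varrho(a):=\min_{i\neq j}\Big\{1,\ \tfrac12|a_i-a_j|,\ \dist(a_j,\partial\Omega)\Big\},\qquad
\Omega_r(a):=\Omega\setminus\bigcup_j\overline B_r(a_j).
\]
(If $n=1$, the term $\frac12|a_i-a_j|$ is omitted.) We denote by $\RR(a)$ the set of maps $v\in H^1_\loc(\overline\Omega\setminus a;\NN)$ such that $v=g$ on $\partial\Omega$, the loop $v|_{\partial B_r(a_j)}$ belongs to $\sigma_j$ for a.e.\ $r<\varrho(a)$, and the \emph{renormalized energy}
\begin{equation}\label{W}
W(v):=\lim_{r\to0}\Big(\frac12\int_{\Omega_r(a)}|\nabla v|^2-M|\log r|\Big)
\end{equation}
is finite. The set $\HH(a)$ consists of those $v\in\RR(a)$ that are smooth harmonic maps in $\Omega\setminus a$. For $v\in\HH(a)$ the stress tensor $T(v):=\nabla v\otimes\nabla v-\frac12|\nabla v|^2\Id$ is divergence free. Hence
\begin{equation}\label{force}
\nabla_{a_j}W(v):=\int_{\partial B_r(a_j)}T(v)\,\mathbf n
\end{equation}
does not depend on $r<\varrho(a)$. Here $\mathbf n$ is the outer normal. The notation is justified in Proposition~\ref{prop:grad}.

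For the circle and a simply connected domain, $\HH(a)$ contains a single map, so the force is a function of $a$. In general the harmonic map equation is nonlinear. It may have many solutions, and nothing obliges the flow to select a minimizer. Moreover, harmonic spheres may bubble off and the cores need not have minimal energy, so that $W$ does not account for all the energy of order one.

The non-uniqueness is also met by Canevari and Segatti \cite{CS2}, for tangent vector fields on a surface with an extrinsic energy. Their idea is to keep the regular part of the field as a \emph{quasi-stationary critical point}. They view the flow at a fixed time as a stationary equation with a small right-hand side, and they obtain the gradient of the renormalized energy at the resulting critical point from the flux of the stress tensor. We take the same point of view, with the whole harmonic map in the role of their phase $\theta$.

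We assume that the initial data satisfy $u_\eps^0=g$ on $\partial\Omega$ and, for some $a^0\in\A$, $v^0\in\RR(a^0)$ and $C_0\in\R$,
\begin{equation}\label{data}
|u^0_\eps|\le R_0,\qquad E_\eps(u_\eps^0)\le ML+C_0,\qquad u_\eps^0\rightharpoonup v^0\ \text{ in }H^1_\loc(\overline\Omega\setminus a^0).
\end{equation}
The excess energy need not be small, and $v^0$ need not be harmonic. For instance, if near each $a_j^0$ the map $v^0$ is a $0$-homogeneous extension of a minimizing closed geodesic, one can take $u_\eps^0=\min\{1,\dist(\cdot,a^0)/\eps\}\,v^0$. Let $\mu_\eps(t):=L^{-1}e_\eps(u_\eps(t))\,dx$. Our main result is the following.

\begin{mainthm}\label{thm:A}
Assume \eqref{F} and \eqref{data}. Every sequence $\eps\to0$ has a subsequence for which there are $T^*\in(0,\infty]$, a locally Lipschitz curve $a\colon[0,T^*)\to\A$ with $a(0)=a^0$, and a non-increasing function $\varphi\colon[0,T^*)\to\R$ with the following properties.
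\begin{enumerate}
\item For every $t<T^*$,
\[
\mu_\eps(t)\rightharpoonup\sum_{j}m_j\delta_{a_j(t)},\qquad E_\eps(u_\eps(t))-ML\to\varphi(t).
\]
If $T^*<\infty$, then $\liminf_{t\uparrow T^*}\varrho(a(t))=0$.
\item Let $K(t)$ be the set of all cluster points in $L^2_\loc(\overline\Omega)$ of sequences $u_\eps(t_\eps)$ with $t_\eps\to t$. Then $K(t)$ is a non-empty, compact and connected subset of $\RR(a(t))$. If $t>0$ and $\varphi$ is continuous at $t$, then $K(t)\subset\HH(a(t))$.
\item For a.e.\ $t<T^*$, the set $\{\nabla_aW(v):v\in K(t)\}\subset(\R^2)^n$ is compact and connected. It carries a probability measure $\nu_t$ such that
\begin{equation}\label{law}
m_ja_j'(t)=-\int\xi_j\,d\nu_t(\xi),\qquad
-\varphi'(t)\ge\int\sum_j\frac{|\xi_j|^2}{m_j}\,d\nu_t(\xi).
\end{equation}
\end{enumerate}
\end{mainthm}

Because the set in (iii) is connected, the average in \eqref{law} can only matter if there is a continuum of harmonic maps, with the same singularities, along which the force varies. The next three theorems remove the average.

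\begin{mainthm}\label{thm:B}
Suppose in addition that, for each $a\in\A$, $\nabla_aW$ takes at most countably many values on $\HH(a)$. Then, for a.e.\ $t<T^*$ and every $v\in K(t)$,
\begin{equation}\label{exact}
m_ja_j'(t)=-\nabla_{a_j}W(v),\qquad v\in\HH(a(t)).
\end{equation}
The assumption holds if $\Omega$ is bounded and $\NN$ has non-positive sectional curvature.
\end{mainthm}

The assumption also holds when $\HH(a)$ is countable up to isometries of $\NN$. For the circle and a bounded, simply connected $\Omega$, \eqref{exact} is the law of \cite{Lin,JS}.

Next, let $\Omega$ be bounded and let $U\subset\A$ be open. A \emph{stable branch} is an $L^2$-continuous map $U\ni a\mapsto v[a]\in\HH(a)$ such that, for some $\eta>0$ and all $a\in U$,
\begin{equation}\label{stable}
w\in\RR(a),\ \ 0<\|w-v[a]\|_{L^2}<\eta\quad\Longrightarrow\quad w\notin\HH(a)\ \text{ and }\ W(w)>W(v[a]).
\end{equation}
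We put $\WW(a):=W(v[a])$. We also define the least total core energy
\begin{equation}\label{Q}
Q:=\inf\Big\{\liminf_{k\to\infty}\big(E_{\eps_k}(w_k)-M|\log\eps_k|\big)-W(w)\Big\}.
\end{equation}
The infimum is over all $a\in\A$, $w\in\RR(a)$, $\eps_k\to0$ and $w_k\rightharpoonup w$ in $H^1_\loc(\overline\Omega\setminus a)$. Core energies for a general $\NN$ are studied in \cite{MRVS1}; we only use the definition \eqref{Q}.

\begin{mainthm}\label{thm:C}
Let $v[\cdot]$ be a stable branch. Then $\WW\in C^1(U)$. Suppose that \eqref{data} holds with $a^0\in U$ and $v^0=v[a^0]$, and that the data are well prepared:
\[
E_\eps(u_\eps^0)=ML+\WW(a^0)+Q+o(1).
\]
Then, until the curve $a$ of Theorem~\ref{thm:A} leaves $U$,
\[
m_ja_j'=-\nabla_{a_j}\WW(a),\qquad u_\eps(t)\to v[a(t)]\ \text{ in }L^2(\Omega),\qquad\varphi(t)=\WW(a(t))+Q .
\]
\end{mainthm}

In the plane, part of the dynamics is the same for all harmonic maps.

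\begin{mainthm}\label{thm:D}
Let $\Omega=\R^2$ and assume \eqref{F} and \eqref{data}.
\begin{enumerate}
\item The sum $\sum_jm_ja_j$ is constant and $\frac{d}{dt}\sum_jm_j|a_j|^2=-2M$. In particular, $T^*<\infty$.
\item If $n\le3$, then $a$ is the maximal solution of
\begin{equation}\label{explicit}
m_ja_j'=-\sum_{k\neq j}(2m_j+2m_k-M)\,\frac{a_j-a_k}{|a_j-a_k|^2},\qquad a(0)=a^0,
\end{equation}
and $\mu_\eps(t)$ converges, for $t<T^*$, without passing to a subsequence.
\item If $n=2$, then $T^*=|a_1^0-a_2^0|^2/8$. If moreover each $u_\eps^0$ is constant outside a fixed disc, the defects annihilate at that time:
\[
\int_{T^*}^\infty\int_{\R^2}\frac{F(u_\eps)}{\eps^2}\,dx\,dt\to0 ,
\]
and $\sup_x\dist(u_\eps(x,t),\NN)\to0$ in measure with respect to $t\in(T^*,\infty)$.
\end{enumerate}
\end{mainthm}

Part (iii) applies to a pair of half-integer defects in the Landau--de Gennes model, with no symmetry or planarity assumption on the data. For a non-abelian example, take the quotient of the round sphere $S^3$ by the quaternion group, with charges $\{\pm\mathrm i\}$, $\{\pm\mathrm j\}$, $\{\pm\mathrm k\}$. By \eqref{explicit}, any two of the three defects attract each other with half the strength of an isolated pair.

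We do not know whether $\nu_t$ can fail to be a Dirac mass outside the cases above. Apart from Theorem~\ref{thm:D}(iii), we do not follow the flow beyond $T^*$.

Besides \cite{CS2}, the proofs draw on the following earlier ideas. The evolution identity for $\mu_\eps$ is used as in \cite{Lin,JS}, and the dissipation inequality follows the scheme of \cite{SS}. The lower bounds rest on the ball construction of Jerrard \cite{Jerrard} and Sandier \cite{Sandier}, adapted to general manifolds in \cite{Canevari,MRVS1}. That point concentrations of the stress tensor exert no force has been exploited in \cite{KMMS,Kortum,DHW}. Connected limits of graphs appear in the work of Agostiniani, Rossi and Savar\'e on singularly perturbed gradient flows \cite{ARS}. The link between \eqref{force} and the Hopf differential is in \cite{BBH,MRVS2}, and weighted energy identities were applied to vortex annihilation in \cite{BCPS}.

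Section~\ref{sec:W} deals with the renormalized energy and its gradient. In Section~\ref{sec:dyn} we pass to the limit in \eqref{flow} and prove the four theorems.

\section{The renormalized energy and its gradient}\label{sec:W}

We use two results of Sacks and Uhlenbeck \cite{SU}. A harmonic map of finite energy from a punctured disc into $\NN$ extends smoothly to the disc. A sequence of harmonic maps with bounded energy on a planar domain has a subsequence that converges in $C^1_\loc$ outside a finite set.

\subsection{The gradient with respect to the singularities}

Let $v\in\RR(a)$, and use polar coordinates around $a_j$. For a.e.\ $r<\varrho(a)$ we have $\frac12\int_0^{2\pi}|\partial_\theta v|^2d\theta\ge m_j$. So the quantity in \eqref{W} increases as $r$ decreases, and
\begin{gather}
\frac12\int_{\Omega_r(a)}|\nabla v|^2\le W(v)+M|\log r|\qquad\text{for }r\le\varrho(a),\label{outer}\\
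\int_0^{\varrho(a)}\Big[\frac12\int_0^{2\pi}r^2|\partial_rv|^2d\theta+\Big(\frac12\int_0^{2\pi}|\partial_\theta v|^2d\theta-m_j\Big)\Big]\frac{dr}r<\infty.\label{neck}
\end{gather}
Both terms in the square bracket are non-negative. We fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$.

\begin{prop}\label{prop:grad}
Let $a\in\A$ and $v\in\HH(a)$.
\begin{enumerate}
\item If $X\in C_c^\infty(\Omega;\R^2)$ is constant near each $a_j$, then
\[
-\int_\Omega T(v):DX=\sum_j\nabla_{a_j}W(v)\cdot X(a_j).
\]
\item For $h\in(\R^2)^n$ let $\Psi_h(x):=x+\sum_jh_j\,\chi\big((x-a_j)/\varrho(a)\big)$. If $|h|/\varrho(a)$ is small, then $v\circ\Psi_h^{-1}\in\RR(a+h)$ and
\[
\big|W(v\circ\Psi_h^{-1})-W(v)-\nabla_aW(v)\cdot h\big|\le\frac{C|h|^2}{\varrho(a)^2}\int_{\Omega_{\varrho(a)/2}(a)}|\nabla v|^2 .
\]
\item If $a^k\to a$, $v_k\in\HH(a^k)$, $\sup_kW(v_k)<\infty$ and $v_k\to v$ in $L^2_\loc$, then $\nabla_aW(v_k)\to\nabla_aW(v)$.
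\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is the divergence theorem in $\Omega_r(a)$. For (ii), let $X:=\Psi_h-\mathrm{id}$. Since $\Psi_h$ is a translation near each $a_j$, a change of variables gives
\[
W(v\circ\Psi_h^{-1})-W(v)=\frac12\int_{\{DX\ne0\}}\Big(|\nabla v\,(\Id+DX)^{-1}|^2\det(\Id+DX)-|\nabla v|^2\Big).
\]
The integrand, including the factor $\frac12$, equals $-T(v):DX+O(|DX|^2|\nabla v|^2)$. We conclude by (i).

For (iii), fix a small $r$. By \eqref{outer}, every subsequence has a further subsequence that converges to $v$ in $C^1_\loc$ in $\Omega_r(a)$ minus a finite set. We compute the flux of $T(v_k)$ on a circle around $a_j$ that avoids this set.
\end{proof}

\subsection{The Hopf differential}

We identify $\R^2$ with $\mathbb C$. For $v\in\HH(a)$, the function
\[
\Phi:=|\partial_1v|^2-|\partial_2v|^2-2\mathrm i\,\partial_1v\cdot\partial_2v
\]
is holomorphic in $\Omega\setminus a$.

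\begin{prop}\label{prop:hopf}
Let $v\in\HH(a)$ and $\xi_j:=\nabla_{a_j}W(v)$. Near $a_j$,
\begin{equation}\label{laurent}
\pi\Phi(z)=-\frac{m_j}{(z-a_j)^2}+\frac{\bar\xi_j}{z-a_j}+O(1).
\end{equation}
If $\Omega=\R^2$, then $|\nabla v(z)|=O(|z|^{-2})$ at infinity, and
\begin{equation}\label{moments}
\sum_j\bar\xi_j=0,\qquad\sum_j\bar\xi_ja_j=M,\qquad\sum_j\bar\xi_ja_j^2=2\sum_jm_ja_j .
\end{equation}
\end{prop}

\begin{proof}
Take $a_j=0$. By \eqref{neck}, the energy of $v$ in $B_{2r}\setminus B_r$ is bounded as $r\to0$. Since $|\Phi|\le|\nabla v|^2$, the mean value property gives $\Phi=O(|z|^{-2})$. The coefficient of $z^{-2}$ is the average, over any small circle, of
\[
z^2\Phi=r^2|\partial_rv|^2-|\partial_\theta v|^2-2\mathrm i\,r\,\partial_rv\cdot\partial_\theta v .
\]
By \eqref{neck}, the square bracket there tends to $0$ along some sequence $r\to0$. Hence this coefficient is $-m_j/\pi$. Next, the complex conjugate of $T(v)\mathbf n$ is $\frac12\Phi\,\mathbf n$. Therefore $\bar\xi_j=\frac1{2\mathrm i}\oint\Phi\,dz$, which proves \eqref{laurent}.

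If $\Omega=\R^2$, then $z\mapsto v(1/z)$ is harmonic with finite energy near $0$, so it is smooth there. Thus $|\nabla v|=O(|z|^{-2})$ and $\Phi=O(|z|^{-4})$. By Liouville's theorem, $\pi\Phi$ is the sum of the principal parts in \eqref{laurent}. The coefficients of $z^{-1}$, $z^{-2}$ and $z^{-3}$ at infinity vanish, and this is \eqref{moments}.
\end{proof}

\subsection{Non-positive curvature and stable branches}

\begin{lemma}\label{lem:npc}
If $\Omega$ is bounded and $\NN$ has non-positive sectional curvature, then $\HH(a)$ is at most countable.
\end{lemma}

\begin{proof}
A weakly harmonic $H^1$ map from a surface, with smooth boundary values, is continuous up to the boundary \cite{Qing}. So the elements of $\HH(a)$ are continuous on $\overline\Omega\setminus a$. This set deformation retracts onto the compact set $\overline{\Omega_r(a)}$. By separability, continuous maps that equal $g$ on $\partial\Omega$ fall into countably many homotopy classes relative to $\partial\Omega$.

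Suppose that $v,w\in\HH(a)$ are in the same class. Lift the homotopy to the universal covers, and let $\psi$ be the distance between the lifts of $v$ and $w$. It is a well-defined function on $\overline\Omega\setminus a$ that vanishes on $\partial\Omega$. It is subharmonic, because the distance function of the universal cover of $\NN$ is convex (see \cite{SY}).

Near $a_j$ we have $|\partial_r\psi|\le|\partial_rv|+|\partial_rw|$, which is in $L^2$ by \eqref{neck}. Thus the averages of $\psi$ on $\partial B_r(a_j)$ are $O(|\log r|^{1/2})$. By the mean value inequality, $\psi$ obeys the same bound pointwise. For $\beta>0$, the maximum principle now gives
\[
\psi(x)\le\beta\sum_j\log\frac{\operatorname{diam}\Omega}{|x-a_j|}.
\]
Hence $\psi=0$ and $v=w$.
\end{proof}

\begin{lemma}\label{lem:branch}
For a stable branch, $\WW\in C^1(U)$ and $\nabla\WW(a)=\nabla_aW(v[a])$.
\end{lemma}

\begin{proof}
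Let $a,b$ lie in a small neighbourhood of $a^*\in U$. By continuity of the branch, $v[a]\circ\Psi_{b-a}^{-1}$ is within $L^2$-distance $\eta$ of $v[b]$. Then \eqref{stable}, Proposition~\ref{prop:grad}(ii) and \eqref{outer} give
\[
\WW(b)\le\WW(a)+\nabla_aW(v[a])\cdot(b-a)+C\big(1+\max\{\WW(a),0\}\big)|b-a|^2 .
\]
Taking $a=a^*$ shows that $\WW$ is bounded above near $a^*$. So the last term is $O(|b-a|^2)$ uniformly, and $a\mapsto\nabla_aW(v[a])$ is continuous by Proposition~\ref{prop:grad}(iii). Exchanging $a$ and $b$ gives the opposite inequality up to $o(|b-a|)$.
\end{proof}

\section{Defect dynamics}\label{sec:dyn}

Let $d:=\dist(\cdot,\NN)$. Fix $\delta>0$ so small that the nearest point projection $\Pi$ is smooth on $\{d<2\delta\}$ and that the following hold on $\{d\le\delta\}$. By \eqref{F} and Taylor's formula,
\begin{equation}\label{taylor}
F\le Cd^2,\quad|\nabla F|\ge cd,\quad D^2F\ge-Cd\,\Id,\quad|P\nabla F|\le Cd^2,
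\end{equation}
where $P(y)$ is the orthogonal projection onto $T_{\Pi(y)}\NN$. By \cite[Lemma~2.1]{MRVS1},
\begin{equation}\label{proj}
|\xi|^2\ge|Dd[\xi]|^2+(1-C_\NN d)\,|D\Pi[\xi]|^2,\qquad C_\NN\delta\le\tfrac12 .
\end{equation}
Also, $F\ge cd^2$ on $\overline B_{R_0}$. All maps below satisfy
\begin{equation}\label{lip}
|u|\le R_0,\qquad|\nabla u|\le C_1/\eps,
\end{equation}
except for the solution at times $t<\eps^2$. For such maps and any $\beta>0$,
\begin{equation}\label{core}
d(u(x))\ge\beta\quad\Longrightarrow\quad\int_{B_\eps(x)}\frac{F(u)}{\eps^2}\ge c(\beta)>0 .
\end{equation}
We write $T_\eps(u):=\nabla u\otimes\nabla u-e_\eps(u)\Id$.

\subsection{A stationary equation with a small right-hand side}

\begin{prop}\label{prop:stat}
Let $V\subset\R^2$ be open. Along a sequence $\eps\to0$, let $u_\eps$ be smooth solutions of
\begin{equation}\label{stat}
\Delta u_\eps-\eps^{-2}\nabla F(u_\eps)=f_\eps\quad\text{in }V
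\end{equation}
that satisfy \eqref{lip}. Assume that $E_\eps(u_\eps;V)\le C$, $\|f_\eps\|_{L^2(V)}\to0$ and $u_\eps\to v$ in $L^2_\loc(V)$. Then $v$ is a smooth harmonic map into $\NN$, and $T_\eps(u_\eps)\rightharpoonup T(v)$ as measures in $V$.
\end{prop}

\begin{proof}
\step1 Suppose that $B_{2r}\subset V$ is a disc with $E_\eps(u_\eps;B_{2r})\le\eta_0$, where $\eta_0$ is a small constant. By \eqref{core}, $d(u_\eps)<\delta$ on $B_r$ for small $\eps$. Drop the index $\eps$, put $h:=\eps^{-2}\nabla F(u)$, and take $\zeta\in C_c^\infty(B_r)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{r/2}$. Squaring \eqref{stat} and integrating by parts gives
\[
\int\zeta^4|f|^2=\int\zeta^4\big(|\Delta u|^2+|h|^2\big)+\sum_i\int\Big(\frac{2\zeta^4}{\eps^2}D^2F(u)[\partial_iu,\partial_iu]+8\zeta^3\partial_i\zeta\;\partial_iu\cdot h\Big).
\]
By \eqref{taylor}, $\eps^{-2}D^2F(u)\ge-C|h|\,\Id$. Let $I:=\int\zeta^2|\nabla\zeta|^2|\nabla u|^2$. Two integrations by parts give $\int\zeta^4|\nabla^2u|^2\le2\int\zeta^4|\Delta u|^2+CI$. With Young's inequality we obtain
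\[
\int\zeta^4\big(|\nabla^2u|^2+|h|^2\big)\le C\int|f|^2+CI+C\int\zeta^4|\nabla u|^4 .
\]
The embedding $W^{1,1}(\R^2)\subset L^2$, applied to $\zeta^2|\nabla u|^2$, yields
\[
\int\zeta^4|\nabla u|^4\le C\eta_0\Big(\int\zeta^4|\nabla^2u|^2+I\Big).
\]
If $\eta_0$ is small, it follows that $u_\eps$ is bounded in $H^2(B_{r/2})$ and $h_\eps$ is bounded in $L^2(B_{r/2})$.

On $B_{r/2}$, therefore, $u_\eps\to v$ uniformly and in $H^1$, and $\int\eps^{-2}F(u_\eps)\le C\eps^2\int|h_\eps|^2\to0$. Hence $T_\eps(u_\eps)\to T(v)$ in $L^1$. By \eqref{taylor}, $|P(u_\eps)h_\eps|\le Cd(u_\eps)|h_\eps|\to0$ in $L^2$. So $v\in H^2$ and $\Delta v\perp T_v\NN$. Thus $v$ is harmonic, and it is smooth by bootstrapping.

\step2 Pass to a subsequence along which $e_\eps(u_\eps)$ and $T_\eps(u_\eps)$ converge as measures. Step~1 applies near every point outside the finite set $Z$ where the limit of $e_\eps(u_\eps)$ has an atom of mass at least $\eta_0$. Since $v$ has finite energy, it is smooth and harmonic across $Z$. The limit of $T_\eps(u_\eps)$ has the form $T(v)+\sum_{x\in Z}A_x\delta_x$ with constant matrices $A_x$. From \eqref{stat},
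\begin{equation}\label{divT}
\Div T_\eps(u_\eps)=(f_\eps\cdot\partial_1u_\eps,\ f_\eps\cdot\partial_2u_\eps),
\end{equation}
which tends to $0$ in $L^1$. As $\Div T(v)=0$, each $A_x\delta_x$ is divergence free. Hence $A_x=0$. The limit does not depend on the subsequence.
\end{proof}

\subsection{Lower bounds and location of the defects}

If $u$ is continuous on a circle and $d(u)<\delta$ there, we call the class of $\Pi\circ u$ the \emph{charge} of $u$ on that circle. If $d(u)<\delta$ on a disc with finitely many holes, the charge on the outer circle splits into the charges on the inner ones \cite[\S2.1]{MRVS2}.

Let $\um(\sigma)$ be the least value of $\sum_im(\sigma^i)$ over all splittings of $\sigma$. This is the singular energy of \cite{MRVS2}. It satisfies $\um\le m$, it is subadditive under splitting, and $\um(\sigma_j)=m_j$. By the Arzel\`a--Ascoli theorem, only finitely many charges have $m$ below a given bound. Together with strict atomicity, this gives $\kappa>0$ such that
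\begin{equation}\label{gap}
\um(\sigma)\ge\kappa\ \text{ for non-trivial }\sigma,\qquad\sum_i\um(\sigma^i)\ge m_j+\kappa
\end{equation}
whenever $\sigma_j$ splits into two or more non-trivial charges $\sigma^i$.

We call $u$ \emph{admissible} if it satisfies \eqref{lip}, $u=g$ on $\partial\Omega$ and $E_\eps(u)\le ML+C_0$. If $\Omega$ is bounded, we extend $u$ to a fixed exterior collar, constant along the normals. This adds a bounded amount of energy. For a disc $B$, we write $r_B$ for its radius and $\um(B)$ for the value of $\um$ at the charge on $\partial B$.

\begin{lemma}\label{lem:balls}
There are $s_1,C_2>0$ with the following property. Put $\Lambda(s):=\log(1+s/(C_2\eps))$. For small $\eps$ and admissible $u$, there are finite families $\BB(s)$, $\eps\le s\le s_1$, of disjoint closed discs whose interiors cover $S:=\{d(u)\ge\delta/2\}$, whose union increases with $s$, and such that
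\begin{equation}\label{inv}
r_B\ge s\,\um(B),\qquad E_\eps(u;B)\ge\frac{r_B}{s}\Lambda(s)\qquad\text{for all }B\in\BB(s).
\end{equation}
\end{lemma}

\begin{proof}
\step1 Consider a circle of radius $r\ge\eps$ that avoids $S$ and has a non-trivial charge $\sigma$. Let $D$ be the maximum of $d(u)$ on it, and let $s:=r/\um(\sigma)$. The one-dimensional Sobolev inequality gives
\[
D^2\le C\eps\int_{\partial B_r}\big(|\partial_\tau d(u)|^2+\eps^{-2}d(u)^2\big).
\]
Hence \eqref{proj} implies
\[
\int_{\partial B_r}e_\eps(u)\ge\frac{1-C_\NN D}{s}+\frac{cD^2}{\eps}\ge\max\Big\{\frac1{2s},\ \frac1s-\frac{C\eps}{s^2}\Big\}.
\]
Take $C_2\ge2C$. Treating the cases $s\le C_2\eps$ and $s\ge C_2\eps$ separately, we get
\begin{equation}\label{circle}
\int_{\partial B_r}e_\eps(u)\ge\frac1{s+C_2\eps}=\Lambda'\Big(\frac r{\um(\sigma)}\Big).
\end{equation}

\step2 Choose a maximal disjoint family of discs $\overline B_\eps(x_i)$ with $x_i\in S$. By \eqref{core}, each has energy at least $c(\delta/2)$, so there are $O(L)$ of them. The discs $B_{3\eps}(x_i)$ cover $S$. We \emph{merge} their closures: as long as two discs meet, we replace them by a disc that contains both and whose radius is the sum of the two radii. The resulting discs are disjoint. If $C_2$ is large, they satisfy $E_\eps(u;B)\ge r_B/(C_2\eps)\ge r_B\Lambda(s)/s$ for every $s>0$. So \eqref{inv} holds for some small $s=s_0\le\eps$.

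\step3 We now increase $s$. Discs with $r_B=s\,\um(B)$ are dilated about their centres so as to keep this equality, and the others stay fixed. For the former, \eqref{inv} persists by \eqref{circle}. For the latter, it persists because $\Lambda(s)/s$ is decreasing. When discs touch, we merge until the family is disjoint again. This preserves \eqref{inv}, since radii add, energies are superadditive and $\um$ is subadditive.

Each merging reduces the number of discs, so there are finitely many. By \eqref{inv}, the total radius is at most $(ML+C)\,s_1/\Lambda(s_1)\le2Ms_1$. Every disc meets $S\subset\Omega$. So for small $s_1$ the discs stay in the extended domain, and the construction continues up to $s_1$.
\end{proof}

\begin{prop}\label{prop:loc}
Let $\rho>0$. There are $\alpha>0$ and $C$ such that the following holds for all $\eps$ small enough in terms of $\rho$. Let $u$ be admissible and let $b\in\A$ satisfy $\varrho(b)\ge4\rho$. Suppose that, for each $j$, the radii $r\in(\rho,2\rho)$ for which $u$ has charge $\sigma_j$ on $\partial B_r(b_j)$ form a set of measure at least $\rho/2$. Then there are points $p_j\in B_{2\rho}(b_j)$, and a finite union $Z$ of discs of total radius at most $C\eps^\alpha$, with these properties.
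\begin{enumerate}
\item If $B\Subset\Omega$ is a disc and $\partial B\cap Z=\emptyset$, then $d(u)<\delta/2$ on $\partial B$. The charge on $\partial B$ is trivial if $B$ contains no $p_i$, and it is $\sigma_j$ if $B$ contains only $p_j$.
\item $E_\eps(u;B_r(p_j))\ge m_j\log(r/\eps)-C$ for $1/L\le r\le\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $M':=M+\kappa$ and choose $\alpha\in(0,1)$ with $M/(1-\alpha)<M'$. For $\eps^\alpha\le s\le s_1$ we have $\Lambda(s)\ge(1-\alpha)L-C$. So \eqref{inv} gives, for small $\eps$,
\begin{equation}\label{count}
\sum_{B\in\BB(s)}\um(B)\le\frac1s\sum_{B\in\BB(s)}r_B<M'.
\end{equation}
Fix $s_2\le s_1$ with $2M's_2<\rho/2$. By hypothesis, there are $r_j\in(\rho,2\rho)$ such that $\partial B_{r_j}(b_j)$ has charge $\sigma_j$ and avoids the discs of $\BB(s_2)$.

Let $\eps^\alpha\le s\le s_2$. The charge $\sigma_j$ splits into the charges of the discs of $\BB(s)$ inside $B_{r_j}(b_j)$. These discs therefore contribute at least $m_j$ to the first sum in \eqref{count}. By \eqref{gap} and \eqref{count}, exactly one of them has a non-trivial charge. We call it $B^j(s)$; its charge is $\sigma_j$. For the same reason, $\BB(s)$ has no non-trivial discs other than $B^1(s),\dots,B^n(s)$.

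Let $Z$ be the union of $\BB(\eps^\alpha)$, and let $p_j$ be the centre of $B^j(\eps^\alpha)$. Then (i) follows. The disc $B^j(s)$ must contain a non-trivial disc of $\BB(\eps^\alpha)$, which can only be $B^j(\eps^\alpha)$. Hence $B^j(s)\subset B_{2M's}(p_j)$. By \eqref{inv}, $E_\eps(u;B^j(s))\ge m_j\Lambda(s)$. This proves (ii) for $r\le2M's_2$. The remaining radii follow by enlarging $C$.
\end{proof}

We subtract (ii) from the bound $E_\eps(u)\le ML+C_0$. In the setting of Proposition~\ref{prop:loc}, this gives
\begin{equation}\label{cons1}
E_\eps(u)\ge ML-C,\qquad E_\eps(u;\Omega_r(p))\le M|\log r|+C\quad(1/L\le r\le\rho).
\end{equation}
Taking $r=1/L$, we also get, for bounded Lipschitz $\phi$,
\begin{equation}\label{cons2}
\Big|\frac1L\int_\Omega\phi\,e_\eps(u)-\sum_jm_j\phi(p_j)\Big|\le C\,\frac{\log L}L\,\|\phi\|_{W^{1,\infty}} .
\end{equation}

\subsection{Construction of the trajectories}

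By standard parabolic theory and the maximum principle, \eqref{flow} has a unique global solution with $|u_\eps|\le R_0$. It is smooth for $t>0$, and $u_\eps-u_\eps^0\in C([0,\infty);H^1)$. The scaling $x=\eps x'$, $t=\eps^2t'/L$ turns \eqref{flow} into a heat equation with a bounded right-hand side. So the gradient bound in \eqref{lip} holds for $t\ge\eps^2$.

At each time $u_\eps$ solves \eqref{stat} with $f_\eps:=L^{-1}\partial_tu_\eps$. Below, $\|\cdot\|$ is the norm of $L^2(\Omega)$. For $s<t$ we have
\begin{equation}\label{energy}
E_\eps(u_\eps(s))-E_\eps(u_\eps(t))=L\int_s^t\|f_\eps\|^2 .
\end{equation}
Thus $u_\eps(t)$ is admissible for $t\ge\eps^2$, and
\begin{equation}\label{L2}
\|u_\eps(t)-u_\eps(s)\|^2\le L(t-s)\big(E_\eps(u_\eps(s))-E_\eps(u_\eps(t))\big)\le CL^2(t-s).
\end{equation}
For bounded Lipschitz $\phi$, an integration by parts gives
\begin{equation}\label{mu1}
\frac d{dt}\int\phi\,d\mu_\eps=-\int\phi|f_\eps|^2-\int f_\eps\cdot(\nabla\phi\cdot\nabla)u_\eps .
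\end{equation}
If $\phi\in C_c^\infty(\Omega)$, then \eqref{divT} turns this into
\begin{equation}\label{mu2}
\frac d{dt}\int\phi\,d\mu_\eps=-\int\phi|f_\eps|^2+\int D^2\phi:T_\eps(u_\eps).
\end{equation}

To compare charges we use the one-dimensional Sobolev inequality on the circles of an annulus $A=B_{r_2}\setminus B_{r_1}$:
\begin{equation}\label{fubini}
\int_{r_1}^{r_2}\max_{\partial B_r}|w|^2\,dr\le C(r_1)\,\|w\|_{L^2(A)}\|w\|_{H^1(A)} .
\end{equation}
If $d(u)<\delta/2$ and $|u-\tilde u|<\delta/2$ on a circle, then $u$ and $\tilde u$ have the same charge there, by linear interpolation.

\begin{prop}\label{prop:traj}
Along a subsequence, there are $T^*\in(0,\infty]$ and a continuous curve $a\colon[0,T^*)\to\A$ with $a(0)=a^0$ such that $\mu_\eps(t)\rightharpoonup\sum_jm_j\delta_{a_j(t)}$ for all $t<T^*$. If $T^*<\infty$, then $\liminf_{t\uparrow T^*}\varrho(a(t))=0$. For every $T<T^*$ there is $C_T$ such that:
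\begin{enumerate}
\item for small $\eps$, $|E_\eps(u_\eps(t))-ML|\le C_T$ on $[0,T]$ and $\int_0^T\|f_\eps\|^2\le C_T/L$;
\item for each small $r$, and $\eps$ small in terms of $r$,
\[
E_\eps\big(u_\eps(t);\Omega_r(a(t))\big)\le M|\log r|+C_T\qquad\text{for }\eps^2\le t\le T;
\]
\item if $\eps^2\le t_\eps\to t<T$, a subsequence of $u_\eps(t_\eps)$ converges, in $L^2_\loc(\overline\Omega)$ and weakly in $H^1_\loc(\overline\Omega\setminus a(t))$, to some $v\in\RR(a(t))$ with $W(v)\le C_T$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\rho$ with $0<4\rho<\varrho(a^0)$, and let $t_k:=\eps^2+kL^{-4}$. In Steps 1--3 the constants may depend on $\rho$.

\step1 Apply \eqref{fubini} to $u_\eps^0-v^0$ and to $u_\eps(t_0)-u_\eps^0$, using \eqref{data} and \eqref{L2}. In any fixed small annulus around $a_j^0$, the map $u_\eps(t_0)$ has charge $\sigma_j$ for all radii outside a set of measure $o(1)$. So Proposition~\ref{prop:loc} applies with $b=a^0$ and gives points $p(t_0)$. By its part (i), arbitrarily small circles around $a_j^0$ eventually enclose $p_j(t_0)$. Hence $p(t_0)\to a^0$.

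\step2 Suppose that $p(t_k)$ has been obtained from Proposition~\ref{prop:loc} and that $\varrho(p(t_k))\ge4\rho$. For all $r\in(\rho,2\rho)$ outside a set of measure $O(\eps^\alpha)$, the map $u_\eps(t_k)$ satisfies $d<\delta/2$ and has charge $\sigma_j$ on $\partial B_r(p_j(t_k))$.

Let $t_k<t\le t_{k+1}$ and $w:=u_\eps(t)-u_\eps(t_k)$. Then $\|w\|\le C/L$ by \eqref{L2}, and $\|\nabla w\|\le C\sqrt L$. By \eqref{fubini}, $u_\eps(t)$ has charge $\sigma_j$ on these circles, for all radii outside a set of measure $O(L^{-1/2})$. So Proposition~\ref{prop:loc} applies to $u_\eps(t)$ with $b=p(t_k)$. It gives points
\begin{equation}\label{near}
p_j(t)\in B_{2\rho}(p_j(t_k)),\qquad t_k<t\le t_{k+1}.
\end{equation}
We iterate until the first time $T_\eps^\rho$ of the form $t_k$ at which $\varrho(p(t_k))<4\rho$, and set $T_\eps^\rho:=\infty$ if there is none. The constants in Proposition~\ref{prop:loc} do not depend on $k$. Hence \eqref{cons1} and \eqref{cons2} hold uniformly for $\eps^2\le t\le T_\eps^\rho$.

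\step3 By \eqref{cons1} and \eqref{energy}, $\int_0^{T_\eps^\rho}\|f_\eps\|^2\le C/L$. Since $\|\nabla u_\eps\|^2\le CL$, \eqref{mu1} gives, for $0\le s<t\le T_\eps^\rho$,
\begin{equation}\label{holder}
\Big|\int\phi\,d\mu_\eps(t)-\int\phi\,d\mu_\eps(s)\Big|\le C\|\phi\|_{W^{1,\infty}}\big(\sqrt{t-s}+L^{-1}\big).
\end{equation}
For $s\geq\eps^2$, take $\phi:=\min\{\rho,\dist(\cdot,\{p_1(s),\dots,p_n(s)\})\}$ and use \eqref{cons2}. We find $\tau>0$, independent of $\eps$, such that for $t-s\le\tau$ each $p_j(t)$ satisfies
\[
|p_j(t)-p_i(s)|\le C\big(\sqrt{t-s}+L^{-1}\log L\big)<\rho/2
\]
for some $i$. The points $p_i(s)$ are at least $4\rho$ apart. So \eqref{near} and an induction on $k$ show that $i=j$.

\step4 Extend $p$ by constants outside $[\eps^2,T_\eps^\rho]$. By Step~3 and the Arzel\`a--Ascoli argument, along a subsequence $T_\eps^\rho\to T^\rho$ and $p$ converges locally uniformly to a continuous curve $a^\rho$ that starts at $a^0$. If $T^\rho<\infty$, then $\varrho(a^\rho(T^\rho))=4\rho$. In particular, $T^\rho>0$. By \eqref{cons2} and \eqref{holder}, $\mu_\eps(t)\rightharpoonup\sum_jm_j\delta_{a_j^\rho(t)}$ for $0\le t<T^\rho$.

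Now let $\rho\to0$ along a sequence, and take a diagonal subsequence. The curves $a^\rho$ are continuous, start at $a^0$ and define the same measures, so they agree on their common intervals. They define a curve $a$ on $[0,T^*)$, where $T^*:=\sup_\rho T^\rho$. If $T^*<\infty$, then $\inf_{t<T^*}\varrho(a(t))=0$, which gives the stated alternative.

Parts (i) and (ii) follow from \eqref{cons1} and \eqref{energy}. In (iii), the compactness, the constraint $v\in\NN$ and the bound on $W(v)$ follow from (ii), after enlarging $C_T$. The charges of $v$ are identified by Proposition~\ref{prop:loc}(i) and \eqref{fubini}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

We start from the subsequence of Proposition~\ref{prop:traj} and extract further subsequences without relabelling.

\step{1 (the energy)} The functions $\varphi_\eps(t):=E_\eps(u_\eps(t))-ML$ are non-increasing, and bounded on compact subsets of $[0,T^*)$ uniformly for small $\eps$. By Helly's theorem we may assume that $\varphi_\eps\to\varphi$ pointwise. This proves (i). By Proposition~\ref{prop:traj}(i), we may also assume that $\|f_\eps(t)\|\to0$ for a.e.\ $t\in(0,T^*)$. We call such times \emph{good}.

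\step{2 (the sets $K(t)$)} Let $Y$ be the set of measurable maps $\Omega\to\overline B_{R_0}$, with the distance $\|e^{-|x|}(u-v)\|$. This distance induces the topology of $L^2_\loc(\overline\Omega)$. Consider the graphs
\[
\Gamma_\eps:=\{(t,u_\eps(t)):\eps^2\le t<T^*\}\subset[0,T^*)\times Y .
\]
Any sequence of subsets of a separable metric space has a subsequence that converges in the sense of Kuratowski \cite[\S29]{Kuratowski}. So we may assume that every point of the closed set $\Gamma$ of cluster points of $(\Gamma_\eps)$ is a limit of points of $\Gamma_\eps$ along the \emph{whole} sequence.

The set $K(t)$ is the slice of $\Gamma$ at $t$. Indeed, by \eqref{L2}, times $t_\eps<\eps^2$ can be replaced by $\eps^2$. In particular, $v^0\in K(0)$. By Proposition~\ref{prop:traj}(iii) and a diagonal argument, $K(t)$ is a non-empty subset of $\RR(a(t))$ on which $W$ is bounded, and
\begin{equation}\label{usc}
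\Gamma\cap([0,T]\times Y)\ \text{ is compact for each }T<T^*.
\end{equation}

Suppose that $K(t)$ is the union of two non-empty compact sets $K_1$ and $K_2$ at distance $2\beta>0$. Choose $t_\eps^1,t_\eps^2\to t$ such that $u_\eps(t_\eps^i)$ converges to a point of $K_i$. By continuity in time, there is $s_\eps$ between $t_\eps^1$ and $t_\eps^2$ with $\dist(u_\eps(s_\eps),K_1)=\beta$. A cluster point of $u_\eps(s_\eps)$ lies in $K(t)$ but in neither $K_1$ nor $K_2$. This contradiction shows that $K(t)$ is connected.

\step{3 (harmonicity)} Let $\varphi$ be continuous at $t>0$, and let $u_\eps(t_\eps)\to v$ with $t_\eps\to t$. By monotonicity,
\[
\beta_\eps:=\varphi_\eps(t_\eps)-\varphi_\eps(t_\eps+1/L)\to0 .
\]
By \eqref{energy}, there is $s_\eps\in[t_\eps,t_\eps+1/L]$ with $\|f_\eps(s_\eps)\|^2\le\beta_\eps$. By \eqref{L2}, $\|u_\eps(s_\eps)-u_\eps(t_\eps)\|^2\le\beta_\eps$. So Proposition~\ref{prop:stat} applies to $u_\eps(s_\eps)$ in each $\Omega_r(a(t))$, and $v\in\HH(a(t))$. This proves (ii). By Proposition~\ref{prop:grad}(iii), $\nabla_aW$ is continuous on $K(t)$ for such $t$. Hence its image is compact and connected.

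\step{4 (the law of motion)} Cover $[0,T^*)$ by a locally finite family of compact intervals $J$ with the following property. There are $b\in\A$ and $\rho<\varrho(b)/2$ such that $|a_j(t)-b_j|<\rho/2$ for $t\in J$. By a diagonal argument, it suffices to work on one such interval. For $\xi\in(\R^2)^n$, let
\[
\phi_\xi(x):=\sum_j(\xi_j\cdot x)\,\chi\Big(\frac{x-b_j}{2\rho}\Big),
\]
and define $G_\eps(t)\in(\R^2)^n$ by
\[
G_\eps(t)\cdot\xi:=-\int D^2\phi_\xi:T_\eps(u_\eps(t)).
\]
The support of $D^2\phi_\xi$ stays at distance at least $\rho/2$ from the defects. So $G_\eps$ is uniformly bounded on $J\cap[\eps^2,\infty)$, by Proposition~\ref{prop:traj}(ii). On $[0,\eps^2]$ we have $|G_\eps|\le CL$. These times contribute $o(1)$ to all the integrals below, and we disregard them.

Let $t$ be good. Every subsequence of $u_\eps(t)$ has a further subsequence that converges to some $v\in K(t)$. Along it, Proposition~\ref{prop:stat} and Proposition~\ref{prop:grad}(i), with $X=\nabla\phi_\xi$, give $G_\eps(t)\to\nabla_aW(v)$. Thus all cluster points of $G_\eps(t)$ lie in $\nabla_aW(K(t))$.

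Let $(\nu_t)_{t\in J}$ be the Young measure generated by a subsequence of $G_\eps$. For an open ball $B\subset(\R^2)^n$ and $\eps_0>0$, we have $\nu_t(B)=0$ a.e.\ on the set of times $t$ at which $G_\eps(t)\notin B$ for all $\eps<\eps_0$. Using countably many $B$ and $\eps_0$, we see that $\nu_t$ is supported on the cluster points of $G_\eps(t)$ for a.e.\ $t$. So it is supported on $\nabla_aW(K(t))$.

Now integrate \eqref{mu2} with $\phi=\phi_\xi$. The term with $|f_\eps|^2$ is $O(1/L)$. For $s<t$ in $J$ we obtain
\[
\sum_jm_j\,\xi_j\cdot\big(a_j(t)-a_j(s)\big)=-\lim_{\eps\to0}\int_s^tG_\eps\cdot\xi=-\int_s^t\!\!\int\zeta\cdot\xi\,d\nu_\tau(\zeta)\,d\tau .
\]
Hence $a$ is Lipschitz on $J$, and the first relation in \eqref{law} holds.

\step{5 (the dissipation)} Let $t$ be good. Since $L^{-1}|T_\eps(u_\eps(t))|\le C\mu_\eps(t)$, every limit of $L^{-1}T_\eps(u_\eps(t))$ has the form $\sum_jA_j\delta_{a_j(t)}$. It is divergence free by \eqref{divT}, so it vanishes. That is,
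\[
L^{-1}\,\nabla u_\eps(t)\otimes\nabla u_\eps(t)\rightharpoonup\sum_jm_j\,\Id\,\delta_{a_j(t)} .
\]
So the quadratic forms $q_\eps(t)[\xi]:=L^{-1}\|(\nabla\phi_\xi\cdot\nabla)u_\eps(t)\|^2$, which are uniformly bounded, converge to $\sum_jm_j|\xi_j|^2$ for a.e.\ $t\in J$. By \eqref{divT},
\[
2\,G_\eps\cdot\xi=2\int f_\eps\cdot(\nabla\phi_\xi\cdot\nabla)u_\eps\le L\|f_\eps\|^2+q_\eps[\xi].
\]
Choose $\xi_j:=G_{\eps,j}(t)/m_j$ and integrate in time. By \eqref{energy} and dominated convergence,
\[
\int_s^t\sum_j\frac{|G_{\eps,j}|^2}{m_j}\le\varphi_\eps(s)-\varphi_\eps(t)+o(1).
\]
Letting $\eps\to0$ and differentiating in $t$ gives the second relation in \eqref{law}. \qed

\subsection{Proofs of Theorems \ref{thm:B}, \ref{thm:C} and \ref{thm:D}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For a.e.\ $t$, the set $\nabla_aW(K(t))$ is connected and at most countable. So it is a single point, and \eqref{law} reduces to \eqref{exact}. The last statement follows from Lemma~\ref{lem:npc}.
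\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The regularity of $\WW$ is Lemma~\ref{lem:branch}. Let $T_U\in(0,T^*]$ be the largest time such that $a([0,T_U))\subset U$. Let $\tau\in[0,T_U]$ be the largest time such that $K(s)=\{v[a(s)]\}$ for a.e.\ $s<\tau$. On $(0,\tau)$, \eqref{law} and Lemma~\ref{lem:branch} give
\[
m_ja_j'=-\nabla_{a_j}\WW(a),\qquad\varphi'\le-\sum_jm_j|a_j'|^2=\frac d{dt}\WW(a).
\]
Fix $t\le\tau$ with $t<T_U$, and set $\varphi(0^-):=\varphi(0)$. Since $\varphi$ is non-increasing and $\varphi(0)=\WW(a^0)+Q$, we get
\[
\varphi(t^-)\le\WW(a(t))+Q .
\]
On the other hand, Proposition~\ref{prop:traj}(iii), the definition \eqref{Q} and the monotonicity of $\varphi_\eps$ give $W(w)+Q\le\varphi(t^-)$ for all $w\in K(t)$. Hence $W\le\WW(a(t))$ on $K(t)$.

We have $v[a(t)]\in K(t)$. For $t=0$ this holds by assumption, and for $t>0$ it holds because $\Gamma$ is closed. By \eqref{stable}, $v[a(t)]$ is an isolated point of $K(t)$. Since $K(t)$ is connected, $K(t)=\{v[a(t)]\}$. Thus $u_\eps(t)\to v[a(t)]$. Using \eqref{Q} once more, we get $\varphi(t)=\WW(a(t))+Q$.

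It remains to show that $\tau=T_U$. If $\tau<T_U$, then $K(\tau)=\{v[a(\tau)]\}$ by the above. By \eqref{usc}, for $s$ slightly larger than $\tau$, every element of $K(s)$ is within $L^2$-distance $\eta$ of $v[a(s)]$. For all but countably many such $s$ we also have $K(s)\subset\HH(a(s))$. Then $K(s)=\{v[a(s)]\}$ by \eqref{stable}, which contradicts the maximality of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
\step1 The relations \eqref{moments} are affine in $\xi$, so they are preserved by averaging. By \eqref{law}, they hold with $\xi_j=-m_ja_j'(t)$ for a.e.\ $t$. The first two give (i).

They also exclude $n=1$. If $n=2$, they give $\bar\xi_1=-\bar\xi_2=M/(a_1-a_2)$ and $m_1=m_2$. If $n=3$, they form a Vandermonde system. Its unique solution is
\[
\bar\xi_j=\sum_{k\ne j}\frac{c_{jk}}{a_j-a_k},\qquad c_{jk}:=2m_j+2m_k-M,
\]
because $c_{jk}=c_{kj}$ and $\sum_{k\ne j}c_{jk}=2m_j$. In both cases we obtain \eqref{explicit}. By Theorem~\ref{thm:A}(i), $T^*$ is the maximal existence time of its solution. This solution is unique, so the limit of $\mu_\eps(t)$ does not depend on the subsequence. This proves (ii).

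\step2 Let $n=2$, and translate so that $a_1^0+a_2^0=0$. Solving \eqref{explicit} gives
\[
a_j(t)=a_j^0\sqrt{1-t/T^*},\qquad T^*=|a_1^0-a_2^0|^2/8 .
\]
Suppose now that each $u_\eps^0$ is constant outside a fixed disc. It suffices to prove (iii) along the subsequence of Theorem~\ref{thm:A}. Put
\[
\chi_R(x):=\chi\Big(\frac x{2R}\Big),\qquad\phi_R:=|x|^2\chi_R,\qquad A_R:=D^2\phi_R-2\chi_R\Id .
\]
The matrices $A_R$ are bounded uniformly in $R$ and supported in $\{R\le|x|\le2R\}$. Since $\tr T_\eps(u)=-2F(u)/\eps^2$, the identity \eqref{mu2} reads
\begin{equation}\label{virial}
\frac d{dt}\int\phi_R\,d\mu_\eps=-\int\phi_R|f_\eps|^2-4\int\chi_R\frac{F(u_\eps)}{\eps^2}+\int A_R:T_\eps(u_\eps).
\end{equation}
We use it twice.

First, integrate \eqref{virial} over $(0,t)$ and let $R\to\infty$ at fixed $\eps$. The last term disappears, because the energy is finite. Letting $t\to\infty$, we get
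\begin{equation}\label{budget}
4\int_0^\infty\!\!\int\frac{F(u_\eps)}{\eps^2}\le\int|x|^2\,d\mu_\eps(0)=\sum_jm_j|a_j^0|^2+o(1).
\end{equation}

Second, fix $R>2|a_1^0|$ and $t<T^*$, and let $\eps\to0$. At a good time $s$, Proposition~\ref{prop:stat} shows that every cluster point of $\int A_R:T_\eps(u_\eps(s))$ has the form
\[
\int A_R:T(v)=-2\int_{\partial B_R}T(v)\mathbf n\cdot x,\qquad v\in\HH(a(s)).
\]
Here we used that $T(v)$ is trace free and divergence free. For the same reason, the last integral is unchanged when $R$ increases. It is $O(R^{-2})$ by Proposition~\ref{prop:hopf}, so it is zero. By Proposition~\ref{prop:traj}(i)--(ii) and dominated convergence, \eqref{virial} gives
\[
\lim_{\eps\to0}\ 4\int_0^t\!\!\int\chi_R\frac{F(u_\eps)}{\eps^2}=\sum_jm_j\big(|a_j^0|^2-|a_j(t)|^2\big).
\]
Subtract this from \eqref{budget} and let $t\uparrow T^*$. We obtain $\int_{T^*}^\infty\int\eps^{-2}F(u_\eps)\to0$.

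Finally, by \eqref{core}, the set of times $t>T^*$ at which $\sup_xd(u_\eps(x,t))>\beta$ has measure tending to $0$, for every $\beta>0$.
\end{proof}

\end{document}
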